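\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fc}{\mathfrak c}
\newcommand{\pf}[1]{\medskip\noindent\textit{Proof of #1.}}

\begin{document}

\title{Fluctuations of the eigenvalue number for $\beta$-models:\\
the sharp regularity of the potential}
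\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the number of eigenvalues in a fixed interval $[a,b]$ for $\beta$-ensembles with any $\beta>0$ and a H\"older potential. We prove the central limit theorem, with variance $2(\beta\pi^2)^{-1}\log n$, if near $a$ and $b$ the equilibrium density is positive and of class $C^\alpha$, where $\alpha>0$ and $\alpha\ge1-2/\beta$. Nothing else is assumed about the equilibrium measure. The exponent is optimal: for every $\beta>2$ and $0<\alpha<1-2/\beta$ we construct a potential for which the theorem fails.
\end{abstract}

\section{Introduction and main results}

Fix $\beta>0$ and let $\lambda_1,\dots,\lambda_n$ have the joint density
\begin{equation}\label{p}
p_{n,\beta}(\lambda_1,\dots,\lambda_n)=Q_{n,\beta}^{-1}[V]\prod_{i=1}^ne^{-n\beta V(\lambda_i)/2}\prod_{i<j}|\lambda_i-\lambda_j|^\beta .
\end{equation}
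For the potentials considered below, the empirical distribution converges to the equilibrium measure $\mu$. Its support $\sigma$ is compact, and for some constant $v^*$
\begin{equation}\label{EL}
v(\lambda):=2\int\log|\lambda-\lambda'|\,d\mu(\lambda')-V(\lambda)\le v^*,\qquad\text{with equality on }\sigma
\end{equation}
(see \cite{ST}). Our subject is the number $\cN$ of eigenvalues in a fixed interval $\Delta=[a,b]$, $a<b$, and its characteristic functional
\[
\hat\Phi_{n,\beta}(x)=E\big\{e^{x_n(\cN-E\cN)}\big\},\qquad x_n=x\pi\log^{-1/2}n .
\]

Smooth linear statistics have fluctuations of order one. They were studied in \cite{Jo} for one-cut potentials, in \cite{S13,BG} for multi-cut potentials, and in \cite{BLS,Pe} for potentials with several derivatives. The variance of $\cN$, in contrast, grows logarithmically. The central limit theorem (CLT) for it goes back to \cite{CL} for the classical ensembles and to \cite{Ki} for the circular and Jacobi $\beta$-ensembles. Shcherbina \cite{S15} proved that $\log\hat\Phi_{n,\beta}(x)\to x^2/\beta$ for $\beta=1,2,4$ and generic polynomial potentials with any number of cuts. Bourgade, Mody and Pain \cite{BMP} obtained the CLT for all $\beta>0$ and generic one-cut analytic potentials. Finer asymptotics are known for $\beta=2$ and regular multi-cut analytic potentials \cite{CFWW}, and for the circular $\beta$-ensemble \cite{CMNN}. Recently Nikeghbali \cite{Ni} showed that, for any $\beta$ and any continuous weight, the number of eigenvalues on a half-line is distributed as a sum of independent Bernoulli variables. Thus the remaining problem for general potentials is to find the variance.

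The present paper determines how much H\"older regularity is needed for the variance to be universal. We use two conditions.

\medskip\noindent\textit{C1. The potential $V$ is locally H\"older continuous, and $V(\lambda)\ge2(1+\epsilon)\log(1+|\lambda|)$ for some $\epsilon>0$.}

\medskip\noindent\textit{C2. In some neighbourhoods of $a$ and $b$ the measure $\mu$ has a positive density of class $C^\alpha$, $0<\alpha<1$.}

\begin{remark}
By (\ref{EL}) and Privalov's theorem, near an interior point of $\sigma$ the density is $C^\alpha$ if and only if $V$ is $C^{1,\alpha}$. Away from $a$ and $b$ there may be infinitely many cuts, zeros of the density, or points outside $\sigma$ where $v=v^*$.
\end{remark}

\begin{theorem}\label{t:1}
Let $\beta>0$, and let C1 and C2 hold with $\alpha\ge1-2/\beta$. Then for all real $t$ and $x$
\begin{equation}\label{main}
\lim_{n\to\infty}\frac{\log E\{e^{t(\cN-E\cN)}\}}{\log n}=\frac{t^2}{\beta\pi^2},\qquad
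\lim_{n\to\infty}\frac{\Var\cN}{\log n}=\frac2{\beta\pi^2},\qquad
\lim_{n\to\infty}\log\hat\Phi_{n,\beta}(x)=\frac{x^2}\beta .
\end{equation}
Moreover, with $s_n^2=2(\beta\pi^2)^{-1}\log n$,
\[
\sup_{k\in\mathbb Z}\Big|s_nP\{\cN=k\}-(2\pi)^{-1/2}e^{-(k-E\cN)^2/2s_n^2}\Big|\to0 .
\]
\end{theorem}

\begin{theorem}\label{t:2}
Let $\beta>2$, $0<\alpha<1-2/\beta$ and $-1<a<b<1$. There is a potential satisfying C1, whose equilibrium density is supported on $[-1,1]$, is positive and $C^\alpha$ there, and is smooth on $[-1,1]\setminus\{a\}$, such that
\[
\liminf_{n\to\infty}\frac{\Var\cN}{\log n}<\frac2{\beta\pi^2}.
\]
By Fatou's lemma, $(\cN-E\cN)/s_n$ then does not converge to the standard Gaussian law.
\end{theorem}

So any $\alpha>0$ suffices for $\beta\le2$, while for $\beta>2$ the threshold is $V\in C^{2-2/\beta}$, endpoint included. For $\beta=4$ it is $C^{3/2}$. We do not determine how small the variance can be below the threshold, and we do not treat endpoints at which the density vanishes.

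The exponent has a simple heuristic meaning. A $C^\alpha$ density can carry a ripple of height $n^{-\alpha}$ whose period is the eigenvalue spacing. The phase of the eigenvalues relative to the ripple is remembered over $R$ spacings with strength $R^{-2/\beta}$, so the total effect of the ripple is $n^{1-\alpha-2/\beta}$. In physics the exponent $2/\beta$ and the resulting pinning for $\beta>2$ are familiar \cite{Ha,Sc}. In the proof we establish this loss of memory by induction on scales (Lemma \ref{l:mix}). It is used to control the loop equation for a rough potential, and the loop equation in turn gives the loss of memory on the next scale.

Several tools are borrowed. The loop equation method is that of \cite{Jo}. Lemma \ref{l:rig} combines an identity of Ameur \cite{Am} with a discrepancy argument in the spirit of \cite{Bl,To}. Conditional laws of log-gases and their dependence on distant points were studied in \cite{DHLM,DM,AS}, and stochastic comparison is used for log-gases in \cite{LG}. Our theta function arises as in the multi-cut expansions \cite{S13,BG}. Lemma \ref{l:PL} rests on the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec, in the form given in \cite{HKS}. Lemma \ref{l:G} uses the duplication method of \cite{Gi,FP} and a decomposition into scales, as in \cite{LRV}.

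\section{Proofs}

\textit{Notation.} We dilate the line by a factor proportional to $n$ and call the new variables $x_i$. The image of $n\mu$ is $\nu$, its density is $\rho$, and we keep the letters $a,b$. We write $B(y,R)=(y-R,y+R)$, and $N(I)$ for the number of points in $I$.

A configuration $\xi$ is a finite set, labelled increasingly by consecutive integers. Its height $h(x)$ is the label of the last point in $(-\infty,x]$ minus $\nu((-\infty,x])$. To the left of all points we use the first label minus one. Relabelling adds an integer to $h$. Fix a smooth even probability density $p$ supported in $[-1,1]$ and put
\[
p_r=r^{-1}p(\cdot/r),\qquad h_r=p_r*h,\qquad N_r=h_r(b)-h_r(a).
\]

Let $M=\log^4n$. A configuration is \emph{good} if $\sup|h|\le CM$. A law is \emph{rigid} if the other configurations have probability $O(n^{-D})$ for every $D$. The constant $C$ is arbitrary but fixed, and will be increased finitely many times. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le Y\log^{C'}n$, where $C'$ may depend on $C$. An \emph{observable} is a function of the unlabelled configuration bounded by a power of $n$, and $\osc F$ is its oscillation over good configurations. Under rigid laws we truncate observables and density ratios outside the good set and drop errors $O(n^{-D})$ without comment. We write $\|F\|_{y,\ell}\prec A$ if $\osc F\prec A$ and
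\[
|F(\xi)-F(\xi')|\prec A\ell/\ell'\quad\text{for good $\xi,\xi'$ that coincide in }B(y,\ell'),\ \ell'\ge\ell .
\]

Theorem \ref{t:2} requires a slightly more general model, with density proportional to $e^{\cH}$, where $\cH=\log p_{n,\beta}+U$. The potential may depend on $n$, with uniform bounds in C1. Let $\gamma=1-\alpha\le2/\beta$ and $\sqrt n\le R_*\le n$. Let $J$ be an interval of length of order $n$. On a proportionally larger interval we assume
\begin{equation}\label{H}
c\le\rho\le C,\qquad|\rho(x)-\rho(y)|\le C(|x-y|/R_*)^\alpha .
\end{equation}
The term $U$ is a finite sum over points $y\in J$,
\begin{equation}\label{U}
U=\sum_yg_y\cos(2\pi h_{r_y}(y)+\theta_y),\qquad r_y\in\{r,2r\},\qquad
\sum_{y\in I}|g_y|\le C(r/R_*)^\alpha\ \text{ if }|I|=r,
\end{equation}
where $1\le r\le R_*n^{-c}$. In Theorem \ref{t:1} we have $U=0$, $R_*=n$, and $J$ is a neighbourhood of $a$ or of $b$.

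For $B=B(y,R)\subset J$ and a good $\xi$, the law $\Pi_B(\xi,\cdot)$ freezes the points outside $B$ and resamples those in $B$, keeping their number, with density proportional to $e^{\cH}$. When the centre is clear we write $\Pi_R$ and $\|F\|_\ell$. By a \emph{conditional law} we mean $\Pi_B(\xi,\cdot)$, possibly with a block of consecutive points of $\xi$ in $B$ frozen as well.

Let $\Lambda=(-d^2/dx^2)^{1/2}$. We call $\psi$ of \emph{type} $(R,S)$ if it is supported in a box of radius $R$ and $|\psi^{(k)}|\le SR^{-k}$ for $k\le3$. Put $A_\psi=\sum_i(\psi(x_i)\partial_i\cH+\psi'(x_i))$. Integration by parts gives the loop equation
\begin{equation}\label{loop}
E\{A_\psi H\}=-E\Big\{\sum_i\psi(x_i)\partial_iH\Big\}.
\end{equation}
Suppose that $\rho$ is positive and H\"older near $\supp\psi$. Substituting $\sum\delta_{x_i}=\nu+dh$ and using (\ref{EL}), we get
\begin{equation}\label{A}
A_\psi=\beta\pi\langle h,\Lambda(\rho\psi)\rangle+\Big(1-\frac\beta2\Big)\int\rho\psi'+\sum_i\psi(x_i)\partial_iU+O\Big(\frac SR\sup|h|^2\Big).
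\end{equation}
Here $\langle h,\Lambda g\rangle$ means the integral against $-dh$ of the continuous function $\pi^{-1}\,\mathrm{p.v.}\int g(y)(x-y)^{-1}dy$. The remainder is $(1-\frac\beta2)\int\psi'dh+\frac\beta2\iint\frac{\psi(x)-\psi(y)}{x-y}\,dh(x)\,dh(y)$, and its bound follows by integrating by parts in each variable.

\pf{Theorem \ref{t:1}} We use five lemmas, which are proved afterwards.

\begin{lemma}\label{l:rig}
Consider the law proportional to $e^{\cH+\sum f(x_i)}$, where $|f|+|f'|\le C$. For $\log^2n\le L\le\sqrt n$, with probability at least $1-\pi ne^{-L}$,
\[
\sup|h|\le CL\log n,\qquad\max_in(v^*-v(\lambda_i))\le CL .
\]
\end{lemma}

\begin{lemma}\label{l:mon}
(i) Conditional laws are rigid. (ii) Under a conditional law, or a law of Lemma \ref{l:rig}, the one-point density of the free points in $J$ is $\prec1$. (iii) Let $\xi,\xi'$ be good, with $h'\ge h$ outside $B$. Let $Z(X)$ and $Z'(X)$ be the densities under $\Pi_B(\xi,\cdot)$ and $\Pi_B(\xi',\cdot)$ of the points with a given block of labels, free under both. Then $Z'/Z$ is nonincreasing in each $X_i$.
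\end{lemma}

\begin{lemma}\label{l:PL}
Let $U=0$ and $\cK(X)=\log Ee^{X-EX}$. For $0<r\le r'\le cn$ and real $s$,
\[
\cK(s(N_r-N_{r'}))\le C(|s|+s^2)\log(2r'/r),\qquad\cK(sN_r)\le C(|s|+s^2)\log(n/r).
\]
\end{lemma}

\begin{lemma}\label{l:mix}
Let $\delta>0$, $1\le\ell\le R$ and $B(y,R)\subset J$. If $\|F\|_{y,\ell}\prec1$, then
\[
\|\Pi_RF\|_{y,R}\prec n^\delta\big(\ell/\min(R,R_*)\big)^\gamma .
\]
\end{lemma}

The next lemma is also used in the proof of Lemma \ref{l:mix}. We therefore state it under the following hypothesis, in which $R\le R_*$ and $\Theta\ge1$:
\begin{equation}\label{M}
\osc\Pi_{R'}F\prec\Theta(\ell/R')^\gamma\quad\text{whenever }\|F\|_{y,\ell}\prec1,\ 1\le\ell\le R'\le R,\ B(y,R')\subset J .
\end{equation}

\begin{lemma}\label{l:W}
Assume (\ref{M}). Let $\psi$ be of type $(R,S)$ with support in $J$, and let $\rho_0$ be the value of $\rho$ at the centre of its box. Let $P,P'$ be laws as in Lemma \ref{l:mon}(ii), with the same frozen points within distance $1$ of $\supp\psi$. Let $\Sigma$ be a set of at most four points and $d(x)=\min(R,\dist(x,\Sigma))$. For each $x\in\supp\psi$ with $d(x)>\Theta$, suppose that either $\Pi_{B(x,d(x))}$ preserves both laws, or $B(x,d(x))$ lies within a frozen block common to both. Then $u=E'h-Eh$ satisfies
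\[
E'A_\psi-EA_\psi=\beta\pi\rho_0\langle u,\Lambda\psi\rangle+O_\prec\big(S/R+S\Theta(R/R_*)^\alpha\big).
\]
\end{lemma}

We also need \cite[Theorems 1.1 and 1.2]{Ni}: for every $\beta>0$ and every positive continuous weight with finite partition function, the generating polynomial of the number of points in $(s,\infty)$ has only negative zeros. The change of variable $y=(b-x)^{-1}$ maps $(a,b)$ to a half-line. It maps (\ref{p}) to an ensemble of the same form whose weight is continuous and vanishes only at $0$. Approximating this weight by positive ones, we see that for $U=0$
\begin{equation}\label{Ber}
\text{the number of points in any interval is distributed as a sum of independent Bernoulli variables.}
\end{equation}

Fix a small $\delta>0$. Put $r_0=n^{-\delta}$ and $r_1=n^{4\delta}$, and take $r_2\asymp n^{1-10\delta/\alpha}$ with $r_2/r_1$ a power of $2$. Let $P$ be the ensemble and $P'$ its tilt by $e^{tN_{r_1}}$, with $t$ bounded. Let $\chi$ be a smooth even function, equal to $1$ on $[-\frac14,\frac14]$ and to $0$ outside $[-\frac12,\frac12]$. For $r=r_1,2r_1,\dots,r_2/2$ define
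\begin{equation}\label{psi}
\psi_r(b+x)=-\frac1\pi\,\chi\Big(\frac x{rQ}\Big)\int\log|x-y|\,(p_r-p_{2r})(y)\,dy,\qquad Q=n^\delta .
\end{equation}
The integral is $O(r^2/x^2)$ for $|x|>4r$. Hence $\psi_r$ is of type $(rQ,CQ^3)$, and $\Lambda\psi_r$ differs from $(p_r-p_{2r})(\cdot-b)$ by $O(Q^{-2})$ in $L^1$. Also $\psi_r(b+x)=\pi^{-1}\log2+O(x^2/r^2)$. By (\ref{loop}) and rigidity, $EA_{\psi_r}=0$ and
\[
E'A_{\psi_r}=tE'\sum_i\psi_r(x_i)p_{r_1}(x_i-b)=t\rho(b)\big(\pi^{-1}\log2+O(r_1^2/r^2)\big)+O(n^{-\delta}).
\]
The tilt does not change the kernels of boxes that avoid $B(a,r_1)\cup B(b,r_1)$. By Lemma \ref{l:mix} we can thus apply Lemma \ref{l:W} with $\Sigma=\{b\pm r_1\}$ and $\Theta=r_1$, and its error is $O(n^{-\delta})$. Summing over $r$, and doing the same at $a$, we obtain
\begin{equation}\label{resp}
(E'-E)(N_{r_1}-N_{r_2})=\frac{2t}{\beta\pi^2}\log\frac{r_2}{r_1}+O(1).
\end{equation}

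The relative entropy of $P'$ with respect to $P$ is at most $\cK(2tN_{r_1})$, which is $O(\log n)$ by Lemma \ref{l:PL}. For $s=\pm\delta^{-1/2}$ the entropy inequality and the same lemma give
\[
s(E'-E)N_{r_2}\le\cK(sN_{r_2})+O(\log n)=O(\log n),
\]
with constants independent of $\delta$. Since $\frac d{dt}\cK(tN_{r_1})=(E'-E)N_{r_1}$, it follows from (\ref{resp}) that
\begin{equation}\label{Kr}
\cK(tN_{r_1})=\big(t^2/\beta\pi^2+O(\sqrt\delta)\big)\log n .
\end{equation}

Up to an additive constant, $\cN-N_{r_0}$ is bounded by $N(B(a,r_0))+N(B(b,r_0))+O(1)$. These two counts have mean $o(1)$ by Lemma \ref{l:mon}, so their exponential moments are bounded by (\ref{Ber}). With Lemma \ref{l:PL} this gives $\cK(s(\cN-N_{r_1}))\le Cs^2\delta\log n$ for fixed $|s|\ge1$ and large $n$. We now use
\[
\cK(X+Y)\le(1-\theta)\cK(X/(1-\theta))+\theta\cK(Y/\theta),\qquad\theta=\sqrt\delta,
\]
in both directions. It shows that (\ref{Kr}) holds for $\cN$ too. Letting $\delta\to0$ proves the first limit in (\ref{main}).

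If $p_j$ are the Bernoulli parameters of $\cN$, then
\[
\cK(t\cN)+\cK(-t\cN)=\sum_j\log\big(1+4p_j(1-p_j)\sinh^2(t/2)\big)=t^2(1+O(t^2))\Var\cN .
\]
Letting $n\to\infty$ and then $t\to0$ gives the second limit. The third follows from $\cK(x_n\cN)=\frac12x_n^2(1+O(x_n))\Var\cN$. The last assertion is the local limit theorem for Bernoulli sums with diverging variance (see \cite{FL}). \hfill$\square$

\pf{Lemma \ref{l:rig}} We use the original variables. Let $\cL(z)=\int\log|z-\lambda|\,d\mu(\lambda)$ and $\zeta=(v^*-v)/2$. By (\ref{EL}), $\cL(\lambda+s)\le\cL(\lambda)+C|s|^\theta$ for $\lambda\in\sigma$ and small real $s$, where $\theta$ is a H\"older exponent of $V$. The principle of domination \cite[Theorem II.3.2]{ST} extends this to all $\lambda$. So $\cL$ is H\"older on $\mathbb R$, and hence on $\mathbb C$. Choose $A$ so that $n\cL$ and $n\zeta$ vary by at most $1$ over distances $n^{-A}$ in a large compact set.

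Put $P_i(z)=\prod_{j\ne i}(z-\lambda_j)$, $\varphi_i=\log|P_i|-n\cL$ and $m_i=\max_\sigma\varphi_i$. By the maximum principle, $\varphi_i\le m_i$ everywhere. Let $q_i(z)$ be the factor by which the joint density changes when $\lambda_i$ is moved to $z$. Fubini's theorem gives
\[
E\Big\{(1+\lambda_i^2)^{-1}\int q_i(z)\,dz\Big\}=\pi .
\]
Moving one point changes $U+\sum f(x_j)$ by $O(1)$. Markov's polynomial inequality on an interval of length $n^{-A}$ around the maximizer of $\varphi_i$ gives
\[
\int q_i\ge n^{-C}\exp\beta\big(m_i-\varphi_i(\lambda_i)+n\zeta(\lambda_i)\big).
\]
So, with the stated probability, $m_i-\varphi_i(\lambda_i)+n\zeta(\lambda_i)\le C(L+\log(2+|\lambda_i|))$ for all $i$. By C1 this forces $|\lambda_i|\le C$, and therefore $n\zeta(\lambda_i)\le CL$ and $\varphi_i(\lambda_i)\ge m_i-CL$.

Let $\varphi(z)=\sum_j\log|z-\lambda_j|-n\cL(z)$ and $m=\sup\varphi$. As $\varphi(\infty)=0$, we have $0\le m\le m_i+C$. Cauchy's estimate in the disc of radius $n^{-A}$ gives $|P_i(z)|\ge|P_i(\lambda_i)|/2$ for $|z-\lambda_i|\le e^{-C'L}$. Thus $\varphi\ge m-CL$ on the boundaries of these small discs. Outside them $\varphi$ is superharmonic, so the bound holds there, including at infinity. Hence $|\varphi|\le CL$ outside the discs, and $|\nabla\varphi(z)|\le CL/\Im z$ for $\Im z\ge s:=n^{-A'}$, with any fixed $A'$.

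The conjugate function of $\varphi$ is $\pm\pi$ times the Poisson extension of $h$. Integrating the gradient bound shows that this extension is $O(L\log n)$ at height $s$. The gradient bound at height $ns$ and the H\"older continuity of $\cL$ show, for $A'$ large, that an interval of length $ns$ contains $O(L)$ points and has $n\mu$-mass $O(1)$. Therefore $h$ differs from its extension at height $s$ by $O(L)$. \hfill$\square$

\pf{Lemma \ref{l:mon}} By (\ref{U}), $\partial_i\partial_jU=o(r^{-2})$, and it vanishes if $|x_i-x_j|>4r$. So $\partial_i\partial_j\cH\ge0$ for $i\ne j$, and $\cH$ is supermodular on ordered configurations. Regard missing labels as points at $\pm\infty$, which exert no force. Let $P,P'$ be two laws with the same free labels, whose frozen points satisfy $y\ge y'$ coordinatewise. Their densities then obey Holley's condition
\begin{equation}\label{Hol}
P(x\vee x')P'(x\wedge x')\ge P(x)P'(x').
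\end{equation}
This condition implies that $P$ stochastically dominates $P'$, and it passes to marginals \cite{KR}.

For (iii), condition each law on the labels that are free for it and frozen for the other. All the frozen data are then surely ordered, so (\ref{Hol}) holds. It is bilinear, so it survives averaging over these data. Passing to the marginal of $X$ gives (iii).

For (i), let $P$ be a conditional law built from $\xi$. Relabel the full ensemble, adding $k=\lceil\sup|h_\xi|+M\rceil+2$ to its height. By Lemma \ref{l:rig}, we can choose values $y'$ for the labels frozen in $P$ so that, given $y'$, we have $|h-k|\le M$ with probability $1-O(n^{-D})$. Call this conditioned law $P'$. Then $y'_i\le\xi_{i-1}$, so the frozen data are ordered and the free points of $P'$ lie to the left of the right end of $B$. Hence (\ref{Hol}) holds, and $h\le k+M$ under $P$ with probability $1-O(n^{-D})$. The lower bound is symmetric.

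For (ii), take a unit interval $I$ in the free region and resample within $I$ a point lying in it. Its density is proportional to $|P(z)|^\beta e^{w(z)}$, where the zeros of the polynomial $P$ are the other points within distance $1$ of $I$. On good configurations $\deg P\prec1$, and $w'\prec1$ by (\ref{H}) and integration by parts against $h$. On all configurations both are at most $n^C$. By Markov's polynomial inequality, the normalized density is bounded by a power of $2+\deg P+\sup|w'|$. Summing over the points in $I$ gives (ii). \hfill$\square$

\pf{Lemma \ref{l:PL}} Let $X,X'$ be configurations of $n$ points, and let $D$ be the difference of their counting functions. Let $X^o,X^e$ be the odd and even points of their union. The counting functions of $X^o,X^e$ are the upper and lower integer parts of the average of those of $X,X'$. Let $\mathcal V$ be the modulus of the Vandermonde determinant. Then
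\[
\log\frac{\mathcal V(X^o)\mathcal V(X^e)}{\mathcal V(X)\mathcal V(X')}=\mathcal E(D):=\iint_{x<y}\Big\lfloor\frac{(D(y)-D(x))^2}4\Big\rfloor\frac{dx\,dy}{(y-x)^2}.
\]
Indeed, $\log\mathcal V=c_{T,n}-\iint_{-T<x<y<T}\binom{N((x,y])}2(y-x)^{-2}dx\,dy+o(1)$ as $T\to\infty$. The product of the one-body weights is the same for both pairs.

By \cite[Theorem 1.2]{HKS}, nonnegative functions on $\mathbb Z^m$ with $f_1(j)f_2(k)\le f_3(\lfloor\frac{j+k}2\rfloor)f_4(\lceil\frac{j+k}2\rceil)$ satisfy $\sum f_1\sum f_2\le\sum f_3\sum f_4$. Apply this to the counting functions of the ensemble restricted to a finite grid, and pass to the limit of Riemann sums. For a linear statistic $F$ with a continuous, compactly supported test function we get
\begin{equation}\label{PL}
\cK(F)+\cK(-F)\le\sup_{X,X'}\big(F(X)-F(X')-\beta\mathcal E(D)\big).
\end{equation}

Consider two probability densities bounded by $C/\ell$, whose supports lie at mutual distances comparable to $\ell$. Since $|k|\le1+2\lfloor k^2/4\rfloor^{1/2}$, the two averages of $D$ differ by at most $1+C\sqrt e$. Here $e$ is the part of $\mathcal E(D)$ coming from the product of the supports. We join $p_r(\cdot-a)$ to $p_{r'}(\cdot-a)$ by $O(\log(2r'/r))$ such steps, through the uniform densities on $[a+2\cdot4^jr,a+3\cdot4^jr]$, and similarly at $b$. For $N_r$ we continue both chains to a scale of order $n$ and join them. The products of supports have bounded overlap. As $|s|(1+C\sqrt e)-ce\le C'(|s|+s^2)$ and $\cK\ge0$, the lemma follows from (\ref{PL}). \hfill$\square$

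\pf{Lemma \ref{l:W}} We first show that for $x\in\supp\psi$
\begin{equation}\label{Hu}
|u(x)-u(y)|\prec\Theta(|x-y|/d(x))^\gamma .
\end{equation}
Lemma \ref{l:mon} gives $|u(x)-u(y)|\prec\min(1,|x-y|)$. This suffices if $d(x)\le\Theta$ or $|x-y|\ge d(x)/2$, and inside a common frozen block $u$ is constant. In the remaining case, $u(x)-u(y)$ is the difference of the two expectations of the number of points between $x$ and $y$. For $|x-y|\ge1$, apply (\ref{M}) to this count. For $|x-y|<1$, apply it to the image $F$ of the count under $\Pi_{B(x,2)}$. Here $\|F\|_{x,2}\prec|x-y|$, by Lemma \ref{l:mon}(ii) and because changing a good configuration beyond distance $\ell'$ changes the force in $B(x,2)$ by $O_\prec(1/\ell')$.

By (\ref{H}), the function $g=(\rho-\rho_0)\psi$ satisfies $|g(x)-g(y)|\le CS(\min(|x-y|,R)/R_*)^\alpha$. We have
\[
\langle u,\Lambda g\rangle=\frac1{2\pi}\iint\frac{(u(x)-u(y))(g(x)-g(y))}{(x-y)^2}\,dx\,dy .
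\]
By symmetry we may take $x\in\supp\psi$. The region $|x-y|<n^{-D}$ is negligible by the Lipschitz bound on $u$. The region $|x-y|>R$ gives $O_\prec(S(R/R_*)^\alpha)$. Since $\alpha+\gamma=1$, (\ref{Hu}) bounds the rest by
\[
S\Theta R_*^{-\alpha}\int_{\supp\psi}\frac{dx}{d(x)^\gamma}\int_{n^{-D}}^R\frac{d\ell}\ell\prec S\Theta(R/R_*)^\alpha ,
\]
up to logarithms.

It remains to treat $\sum\psi(x_i)\partial_iU$ in (\ref{A}). If $r>R$, it is $\prec S(r/R_*)^\alpha R/r\le S(R/R_*)^\alpha$. If $r\le R$, it is a sum of $O(R/r)$ observables, each of size $\prec S(r/R_*)^\alpha$ and depending on a box $B(x,Cr)$ with $x\in\supp\psi$. By (\ref{M}), the difference of expectations gains a factor $\Theta\min(1,r/d(x))^\gamma$ for each. The sum is $\prec S\Theta(r/R_*)^\alpha(R/r)^{1-\gamma}=S\Theta(R/R_*)^\alpha$. \hfill$\square$

\pf{Lemma \ref{l:mix}} We begin with two observations.

\emph{Localization.} Let $F^{(j)}(\xi)$ be the value of $F$ after $\xi$ is replaced outside $B(y,2^j\ell)$ by the quantiles of $\nu$. This replacement preserves goodness. If $\|F\|_\ell\prec A$, then
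\begin{equation}\label{tel}
F=F^{(0)}+\sum_{1\le j\le k}(F^{(j)}-F^{(j-1)})+O_\prec(A2^{-k}),
\end{equation}
where the $j$th term depends only on $B(y,2^j\ell)$ and has oscillation $\prec A2^{-j}$.

\emph{Covariances.} Let $P$ be a rigid law preserved by $\Pi_R$, and let $H$ be an observable with $\partial_iH\prec1/L$ on good configurations for $x_i\in B(y,R)$. Linear interpolation between two good configurations shows that $H-\Pi_{R'}H\prec R'/L$ for $R'\le R$. Orthogonality of the increments of the reverse martingales $\Pi_{R'}F$ and $\Pi_{R'}H$ gives
\begin{equation}\label{cov}
E\{FH\}-E\{\Pi_RF\,\Pi_RH\}\prec\frac\ell L\osc F+\sum_{R'=2^j\ell\le R}\frac{R'}L\osc\Pi_{R'}F .
\end{equation}

The main step is the following lemma. Put
\[
q_R(x)=\frac{R\,1_{|x|>R}}{\pi|x|\sqrt{x^2-R^2}},\qquad T_{y,R}(\xi)=\int q_R(x-y)h(x)\,dx .
\]
Since $\int q_R=1$, the value of $T_{y,R}$ modulo $1$ does not depend on the labels.

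\begin{lemma}\label{l:step}
Let $\delta>0$ and $\kappa=\delta/C_1$, with $C_1$ a large absolute constant. Let $n^\delta\le\ell\le R\le R_*n^{-3\delta/\alpha}$ and $K=R/\ell\le n^\kappa$. Assume (\ref{M}) with $\Theta=n^{2\delta}$. If $|F|\le1$ and $F$ depends only on the points in $B(y,\ell)$, then on good configurations
\[
\Pi_RF=z_0+\Re\big(z_1e^{2\pi iT_{y,R}}\big)+O_\prec(K^{-1}+K^{-4/\beta}),
\]
with constants $z_0$ and $z_1\prec K^{-2/\beta}$. In particular $\osc\Pi_RF\prec K^{-\gamma}$.
\end{lemma}

Assuming this, we prove
\begin{equation}\label{ind}
\|F\|_\ell\prec1\ \Longrightarrow\ \|\Pi_RF\|_R\prec(\ell/R)^\gamma\qquad\text{for }n^\delta\le\ell\le R\le R_*n^{-3\delta/\alpha}.
\end{equation}
We increase the range of $R$ by a factor $n^\kappa$ at each step, so the number of steps is bounded. The induction hypothesis gives (\ref{M}) in the new range with $\Theta=n^{\delta+\kappa}$. At the first step (\ref{M}) is trivial.

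Let $R_1=Rn^{-\kappa}$. If $\ell<R_1$, then $\Pi_RF=\Pi_R\Pi_{R_1}F$ and $\|\Pi_{R_1}F\|_{R_1}\prec(\ell/R_1)^\gamma$. Apply (\ref{tel}) to $\Pi_{R_1}F$, or to $F$ itself if $\ell\ge R_1$, and apply Lemma \ref{l:step} to each term. This gives $\osc\Pi_RF\prec(\ell/R)^\gamma$.

Now let $\xi,\xi'$ coincide in $B(y,L)$, where we may assume that $L/R$ exceeds a large power of $\log n$. The forces that they exert in $B(y,R)$ differ by $O_\prec(1/L)$. So the ratio $H$ of the two conditional densities satisfies $H=1+O_\prec(R/L)$ and $\partial_iH\prec1/L$ on good configurations. The direct dependence of $F$ on the exterior contributes $O_\prec(\ell/L)$, and (\ref{cov}) gives
\[
\Pi_RF(\xi')-\Pi_RF(\xi)\prec\frac\ell L+\sum_{R'=2^j\ell\le R}\frac{R'}L\Big(\frac\ell{R'}\Big)^\gamma\prec\Big(\frac\ell R\Big)^\gamma\frac RL .
\]
This proves (\ref{ind}).

For $\ell<n^\delta$ use $\|F\|_{n^\delta}\prec1$. For $R>R_*n^{-3\delta/\alpha}$ use that averaging does not increase the oscillation, and repeat the last argument. As $\delta$ is arbitrary, the lemma follows. \hfill$\square$

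\pf{Lemma \ref{l:step}} Let $y=0$ and $T=T_{0,R}$. We may assume that $K$ exceeds a large power of $\log n$. Put
\[
\omega(x)=\frac{1_{|x|<\ell}}{\pi\sqrt{\ell^2-x^2}},\qquad s=\int\omega h,\qquad\fc=\frac{\beta\pi^2}{\log4K}.
\]
Let $X$ be the block of points whose labels have their $\nu$-quantiles in $B(0,\ell+C'M)$. Call $X$ good if each of its points is within $CM$ of its quantile. For $C'\gg C$, a good $X$ determines $h$ on $B(0,\ell)$. Let $Z,Z'$ be the densities of $X$ for two good exteriors $\xi,\xi'$, and let $\tau=T(\xi')-T(\xi)$. We claim that for good $X$
\begin{equation}\label{rank}
\log(Z'(X)/Z(X))=\fc\,\tau s(X)+\mathrm{const}+O_\prec(1/K).
\end{equation}

Comparing both exteriors with a relabelled copy of $\xi$, we may assume $h'\ge h$ outside the box. Then $f_i:=-\partial_i\log(Z'/Z)\ge0$ by Lemma \ref{l:mon}(iii). Let $P,P'$ be the two laws conditioned on $X$. Then $u=E'h-Eh$ vanishes on the span of $X$ and equals $h'-h$ outside the box. For $\psi$ supported in the box, moving all points along $\psi$ shows that
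\[
-\sum_if_i\psi(X_i)=E'A_\psi-EA_\psi .
\]
Apply Lemma \ref{l:W}, with $\Sigma$ consisting of $\pm R$ and the two ends of $X$. For $\psi$ of type $(R,n^{C\kappa})$ and $C_1$ large we get
\begin{equation}\label{force}
-\sum_if_i\psi(X_i)=\beta\pi\rho(0)\langle u,\Lambda\psi\rangle+O(n^{-2\kappa}).
\end{equation}

We use two test functions. The Green function of $\Lambda$ on $(-R,R)$ is
\[
G(x,z)=\frac1\pi\log\frac{R^2-xz+\sqrt{(R^2-x^2)(R^2-z^2)}}{R|x-z|}.
\]
For $|z|>R$ we have $-\Lambda_zG(x,z)=\sqrt{R^2-x^2}/(\pi|z-x|\sqrt{z^2-R^2})$. Hence $\Psi=\pi(\log4K)^{-1}G\omega$ satisfies
\[
\Psi=1+O(K^{-2})\ \text{ on }B(0,\ell),\qquad\Lambda\Psi=\frac\pi{\log4K}(\omega-q_R)+O_{L^1}(1/K).
\]
Call $x$ interior if $|x|\le\ell(1-K^{-2})$. For such $x$ let $Q_x(z)=\sqrt{(z^2-\ell^2)_+}/|z-x|$. The boundary values of the analytic function $\sqrt{z^2-\ell^2}/(z-x)$ show that $\Lambda Q_x(z)=(\pi\omega(x)(z-x)^2)^{-1}$ for $|z|>\ell$. Also $Q_x-1=O(\ell/|z|)$ for $|z|>2\ell$, with the corresponding bounds on derivatives. So $\Psi_x=\Psi+(Q_x-1)\chi(\cdot/R)$ is $O(K^{-2})$ on $B(0,\ell)$, and outside this interval
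\[
\Lambda\Psi_x(z)=\frac1{\pi\omega(x)(z-x)^2}-\frac\pi{\log4K}\,q_R(z)+O_{L^1}(1/K).
\]

These functions have square root singularities at $\pm\ell,\pm R$, and their images under $\Lambda$ have inverse square root singularities, with coefficients polynomial in $K$. Replace $R$ by $R-2w$ in $G$ and convolve with $p_w$, where $w=\ell n^{-C_0\kappa}$ and $C_0$ is a large absolute constant. The new functions are of type $(R,n^{C\kappa})$ and are supported in the box. On the span of $X$ they differ by $O(n^{-2\kappa})$ from the values just stated on $B(0,\ell)$, and their images under $\Lambda$ change by $O(n^{-2\kappa})$ in $L^1$.

Since $f_i\ge0$, applying (\ref{force}) first to $\Psi$ and then to $\Psi_x$ gives
\begin{equation}\label{two}
\sum_if_i=\fc\,\tau\rho(0)+O_\prec(1/K),\qquad
\beta\int\frac{u(z)\,dz}{(z-x)^2}=\omega(x)\big(\fc\,\tau+O_\prec(1/K)\big).
\end{equation}
Direct differentiation gives, for interior $X_i$,
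\[
f_i=\beta\int\frac{u(z)\,dz}{(z-X_i)^2}-(E'-E)\partial_iU .
\]
The last term is $O(r^{\alpha-1}R_*^{-\alpha})$ and vanishes unless $X_i$ is within $4r$ of an end of $X$. The sum of its moduli is therefore $\prec(\ell/R_*)^\alpha\le1/K$. The sum of $\omega(X_i)$ over interior points is $\rho(0)+O_\prec(1/K)$. Thus, by (\ref{two}), the interior points account for the whole of $\sum f_i$ up to $O_\prec(1/K)$. By positivity,
\[
\sum_i\big|f_i-\fc\,\tau\,\omega(X_i)1_{\{X_i\text{ interior}\}}\big|\prec1/K .
\]
Integrate this along the segment between two good blocks. Since the non-interior part of $s$ is $O_\prec(1/K)$, we obtain (\ref{rank}).

We now sum over the labels. The restriction of $h$ to $B(0,\ell)$ is described by the unlabelled configuration $\bar\xi$ there and an integer $k$, with $s=s_0(\bar\xi)+k$. Fix an exterior $\xi$, and let $\pi_k(\bar\xi)\,dm(\bar\xi)$ be the law of $(\bar\xi,k)$ restricted to the event that $X$ is good. Relabelling $\xi$ by one increases both $T$ and $k$ by one. So (\ref{rank}) with $\tau=1$ gives, for some constant $m_1$,
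\[
\int\sum_k|\pi_{k-1}-\lambda_k\pi_k|\,dm\prec\frac1K,\qquad\lambda_k=\frac{g_{k-1}}{g_k},\quad g_k=e^{-\fc(s_0+k-m_1)^2/2}.
\]
Solve this recursion in both directions from the maximizer $k_0$ of $g_k$. An error made at an index $j$ propagates away from $k_0$ proportionally to $g_k$, hence with Gaussian decay. So $\pi_k=A(\bar\xi)g_k+e_k$, where $A=\pi_{k_0}/g_{k_0}$ and
\[
\int\sum_k\max(1,\lambda_k)|e_k|\,dm\prec1/K .
\]
Any other good exterior $\xi'$ can be labelled so that $0\le\tau<1$. By (\ref{rank}), its law of $(\bar\xi,k)$ is proportional to $\lambda_k^\tau\pi_k\,dm$, up to $O_\prec(1/K)$ in total variation. Moreover $\lambda_k^\tau g_k=e^{\fc\tau(\tau-1)/2}e^{-\fc(s_0+k-m_1-\tau)^2/2}$. Poisson summation over $k$ yields
\[
\Pi_RF(\xi')=\frac{\int F\,\vartheta(s_0-m_1-\tau)A\,dm}{\int\vartheta(s_0-m_1-\tau)A\,dm}+O_\prec(1/K),\qquad
\vartheta(x)=\sum_{j\in\mathbb Z}(4K)^{-2j^2/\beta}e^{2\pi ijx}.
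\]
Expanding the quotient proves the lemma. \hfill$\square$

\bigskip

\pf{Theorem \ref{t:2}} Denote the exponent in the statement by $\alpha_0$. From now on $\gamma=2/\beta$ and $\alpha=1-\gamma>\alpha_0$. A positive probability density $\rho$ on $[-1,1]$ is the equilibrium density of
\[
V_\rho(\lambda)=2\int\log|\lambda-\lambda'|\rho(\lambda')\,d\lambda'+\dist(\lambda,[-1,1])+C .
\]
Call $\rho$ admissible if it is smooth on $[-1,1]$ and constant near $a$ and near $b$. We shall find $c_*>0$ with the following property. For each admissible $\rho$ and all large $n$ there is an admissible $\tilde\rho$, equal to $\rho$ outside $(a,a+o(1))$, such that $\|\tilde\rho-\rho\|_{C^{\alpha_0}}=o(1)$ and, for $V_{\tilde\rho}$,
\begin{equation}\label{def}
\Var\cN\le(2/\beta\pi^2-c_*)\log n .
\end{equation}
The theorem follows by iterating along a rapidly growing sequence $n_k$. Each perturbation is taken so small that the series converges in $C^{\alpha_0}$ and the variances at the earlier $n_j$ change by at most $1$ in total.

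Fix $\rho$, and choose the dilated coordinate so that $a=0$ and $\rho=1$ on $J=B(0,cn)$. A superscript $0$ refers to this model, and $h$ is defined with its $\nu$. The constants $c_1=10^{-3},c_2,c_3,c_4$ below depend only on $\beta$. Let $\eta>0$ be small compared with them and with $\alpha-\alpha_0$. Put
\[
\varepsilon=n^{-\alpha+4\eta},\qquad R_*=n^{1-5\eta/\alpha},\qquad R_0=n^{\alpha/4}.
\]
Take $\varpi\in C_c^\infty$ with $\int\varpi=\int x\varpi=0$ and $\int\varpi(x)e^{2\pi ix}dx\ne0$. We set
\[
\tilde\rho=\rho+\sum_{y\in Y}\varepsilon_y\varpi(\cdot-y),\qquad0\le\varepsilon_y\le\varepsilon ,
\]
where $Y\subset[n^{1-2\eta},n^{1-\eta}]$ is a $\frac12$-separated set to be chosen. In the original variables the perturbation has $C^{\alpha_0}$ norm $O(\varepsilon n^{\alpha_0})=o(1)$. It adds $\sum\varepsilon_yW_y$ to $\cH$, where
\[
W_y=-\beta\sum_iw(x_i-y),\qquad w=\log|\cdot|*\varpi .
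\]
Since $w'=O(|x|^{-3})$, we have $\|W_y\|_{y,1}\prec1$. We need two lemmas on the unperturbed model.

\begin{lemma}\label{l:St}
Either let $I=\supp\nu$, $R=n$ and $P=P^0$, or let $I=B(y,R)\subset J$, $R\ge R_0$ and $P=\Pi_I^0(\xi,\cdot)$. Let $G_I$ be the Green function of $\Lambda$ on $I$. Let $k_j$ be translates of kernels $p_{r_j}$ with $r_j\ge R^{19/20}$, supported in $I$ at distance of order $R$ from its ends. Then there are constants $m_j$ such that $X_j=\langle h,k_j\rangle-m_j$ satisfy
\[
E\{X_iH(X)\}=\sum_j\frac{\langle k_i,G_Ik_j\rangle}{\beta\pi}E\{\partial_jH\}+O_\prec(L^2R^{-1/20})\,E\Big\{|H|+\sum_j|\partial_jH|\Big\}
\]
for smooth $H$ and $L\ge M$. This holds up to the contribution of the event that $\sup|h|>L$ or a free point is farther than $L$ from $I$. In the first case $m_j=\langle m,k_j\rangle$, with a function $m$ such that $m'=O(1/n)$ on $J$. In the second case $m_j=T_{y,R}(\xi)+O_\prec(r_j/R)$ if $k_j$ is centred at $y$.
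\end{lemma}

\begin{lemma}\label{l:mic}
There are $c_2>0$ and constants $z_0$, $z_1$ with $|z_1|=R_0^{-\gamma}n^{o(1)}$ such that, for $0\le y\le n^{1-\eta}$,
\[
\Pi^0_{B(y,R_0)}W_y=z_0+\Re\big(z_1e^{2\pi i(T_{y,R_0}+y)}\big)+O(R_0^{-\gamma}n^{-c_2}).
\]
\end{lemma}

\emph{Step 1. Replacing the ripple by a function of $h_r$.} Let $c_3=\min(c_2,c_1\alpha/4)$, $\theta=\arg z_1$ and
\[
C_{r,y}=r^{-\gamma}\cos\big(2\pi(h_r(y)+y)+\theta\big).
\]
Let $R\ge R_0$ and $R/r\asymp n^{c_3}$. Lemma \ref{l:St} with $H=e^{isX}$ gives the Gaussian differential equation for the characteristic function of $h_r(y)$ under $\Pi_R^0$, with an additive error $O_\prec(R^{-1/20})$. The variance is $(\beta\pi^2)^{-1}\log(R/r)+\mathrm{const}+O(r/R)$. Hence, for a constant $B_0>0$,
\begin{equation}\label{coarse}
\Pi^0_RC_{r,y}=B_0R^{-\gamma}\big(\cos(2\pi(T_{y,R}+y)+\theta)+O_\prec(n^{-c_3})\big).
\end{equation}
Put $B_n=|z_1|R_0^\gamma/B_0=n^{o(1)}$. We first replace every $W_y$ by $B_nC_{r,y}$ with $r=R_0n^{-c_3}$. We then double $r$ repeatedly until $r\asymp n^{1-c_1}$.

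In each replacement we interpolate linearly between the two Hamiltonians. All intermediate models satisfy (\ref{H}) and (\ref{U}). Let $F_y$ be the difference of the two observables being exchanged, and let $R=rn^{c_3}$. By Lemma \ref{l:mic} and (\ref{coarse}), $\osc\Pi^0_RF_y\le R^{-\gamma}n^{-c_3/2}$.

The kernel $\Pi_R$ of the intermediate model differs from $\Pi_R^0$ in total variation by $O_\prec(\varepsilon R)$ in the first replacement, where $\osc F_y\prec1$. In the others it differs by $O_\prec(\varepsilon B_nr^{-\gamma}R)$, and $\osc F_y\le2^2B_nr^{-\gamma}$. By the choice of $R_0$ and $c_3$, in all cases
\[
\osc\Pi_RF_y\le R^{-\gamma}n^{-c_3/3}.
\]
Lemma \ref{l:mix} also gives $\|\Pi_{R'}F_y\|_{R'}\le n^{o(1)}R'^{-\gamma}$ for $R'\le R_*$, starting from $R'=1$ in the first replacement and from $R'=2r$ in the others. So the $j$th term of (\ref{tel}) for $\Pi_RF_y$ has oscillation at most $n^{o(1)}R^{-\gamma}\min(n^{-c_3/3},2^{-j})$. Applying Lemma \ref{l:mix} to each term, we get
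\[
\osc\Pi_{R'}F_y\le R'^{-\gamma}n^{-c_3\alpha/4},\qquad R\le R'\le R_* .
\]

Let $H=N_{R_*}$ or $H=N_{R_*}^2$, so that $H\prec1$ and $\partial_iH\prec1/R_*$. By (\ref{cov}) with radius $R_*$,
\[
|\Cov(F_y,H)|\le n^{o(1)}\big(R^\alpha/R_*+n^{-c_3\alpha/4}R_*^{-\gamma}\big)\le n^{-c_4}R_*^{-\gamma}.
\]
The derivative of $EH$ along the interpolation is thus at most $n\varepsilon R_*^{-\gamma}n^{-c_4}\le n^{-c_4/2}$. There are $O(\log n)$ replacements. Hence, up to $o(1)$, the variance of $N_{R_*}$ for $\tilde\rho$ equals its variance under the law proportional to $e^UP^0$, where
\[
U=B_n\sum_y\varepsilon_yC_{r,y},\qquad r\asymp n^{1-c_1}.
\]

\emph{Step 2. Passing to a Gaussian field.} We choose $Y$ among the solutions of $y+(p_r*m)(y)+\theta/2\pi\in\mathbb Z$, with $m$ from Lemma \ref{l:St}. These solutions have spacing $1+o(1)$. Then
\[
U=\sum_yg_y\cos\varphi_y,\qquad\varphi_y=2\pi(h_r(y)-(p_r*m)(y)),\qquad g_y=B_n\varepsilon_yr^{-\gamma},\qquad\sum_yg_y\le n^{c_1}.
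\]
Let $X$ be the vector of the variables of Lemma \ref{l:St} that enter $U$ and $N_{R_*}$. Let $X'$ be an independent centred Gaussian vector with the covariance given there. Let $N$ be $N_{R_*}$ with the constants $m_j$ subtracted. For $j=0,1,2$, let $I_j(\tau)$ be the expectation of $N^je^U$ evaluated at $\sqrt\tau X+\sqrt{1-\tau}X'$.

Differentiate in $\tau$ and use Lemma \ref{l:St} with $L=n^{3c_1}$. The exceptional event has probability at most $\exp(-n^{2c_1})$ by Lemma \ref{l:rig}, while $|U|\le n^{c_1}$. The main terms cancel, and
\[
|I_j'|\le\tau^{-1/2}n^{-1/30}(I_0+I_2).
\]
By Gronwall's inequality we may therefore compute the variance in the Gaussian model. For that model put
\[
Z(\psi)=E\exp\sum_yg_y\cos(\varphi_y+\psi_y),\qquad\psi_y^*=\Cov(N,\varphi_y),\qquad\cD=-\frac{d^2}{dt^2}\log Z(t\psi^*)\Big|_{t=0}.
\]
The Cameron--Martin formula gives $Ee^{tN+U}=e^{t^2EN^2/2}Z(t\psi^*)$. Hence, for $\tilde\rho$,
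\begin{equation}\label{top}
\Var N_{R_*}=\frac2{\beta\pi^2}\log\frac n{R_*}-\cD+O(1).
\end{equation}

\begin{lemma}\label{l:G}
One can choose $Y$ and $\varepsilon_y$ so that $\cD\ge2c_*\log n$, where $c_*>0$ depends only on $\beta$ and $\eta$.
\end{lemma}

\emph{Step 3. The small scales.} The density $\tilde\rho$ is constant within distance $n^{1-2\eta}/2$ of $a$ and of $b$. Take $r_1\asymp\log^{50}n$ with $R_*/r_1$ a power of $2$, and use the functions (\ref{psi}) with $Q=\log^{10}n$. For $r_1\le r<R_*$ and $r'\in\{r_1,R_*\}$, formulas (\ref{loop}) and (\ref{A}) give
\[
\Cov\big(h_r(b)-h_{2r}(b),N_{r'}\big)=\frac1{\beta\pi}\int\psi_r(x)p_{r'}(x-b)\,dx+O(\log^{-2}n),
\]
and similarly at $a$. Summing over dyadic $r$, we find
\[
\Cov(N_{r_1}-N_{R_*},N_{r_1})=\frac2{\beta\pi^2}\log\frac{R_*}{r_1}+O(1),\qquad\Cov(N_{r_1}-N_{R_*},N_{R_*})=O(1).
\]
With (\ref{top}) this gives $\Var N_{r_1}\le(2/\beta\pi^2-2c_*)\log n+O(1)$.

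Let $r_0=\log^{-C}n$ with $C$ large. Then $\Var(\cN-N_{r_0})=O(1)$, by Lemma \ref{l:mon}(ii) and (\ref{Ber}). Lemma \ref{l:PL} with $s=\pm1/\log\log n$ gives $\Var(N_{r_0}-N_{r_1})=O((\log\log n)^2)$. This proves (\ref{def}). \hfill$\square$

\pf{Lemma \ref{l:St}} Let $w=R^{9/10}$, and let $I'$ be $I$ shortened by $2w$ at each end. Put $\psi=\rho^{-1}p_w*G_{I'}k_i$, a function of type $(CR,R^{3/10}\log^2R)$. Let $k_i^\flat=-\Lambda G_Ik_i$ outside $I$. Then
\[
\Lambda(\rho\psi)=k_i-k_i^\flat+O_{L^1}\big(w/r_i+\sqrt{w/R}\big),\qquad
\sum_l\psi(x_l)k_j(x_l)=\langle k_i,G_Ik_j\rangle+O_\prec(LR^{-1/20}).
\]
Insert this in (\ref{loop}) and (\ref{A}). In the second case $\int\rho\psi'=0$, and we take $m_i=\langle h,k_i^\flat\rangle$, which is determined by $\xi$. For a centred kernel $k_i^\flat=q_R(\cdot-y)(1+O(r_i/R))$. In the first case $h$ vanishes farther than $L$ from $I$, so $\langle h,k_i^\flat\rangle=O(L^{3/2}n^{-1/2})$. The term $\int\rho\psi'$ then gives $m=(\beta\pi)^{-1}(1-\beta/2)G_I(\rho'/\rho)$. \hfill$\square$

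\pf{Lemma \ref{l:mic}} The unperturbed model satisfies (\ref{H}) with $n$ in place of $R_*$. First let $y=0$. Take $\delta=\alpha/10$ in Lemma \ref{l:step} and put $\ell=R_0n^{-\kappa}$. By Lemma \ref{l:mix}, $\|\Pi^0_\ell W_0\|_\ell\le n^{o(1)}\ell^{-\gamma}$. Apply Lemma \ref{l:step} to the terms of (\ref{tel}). We obtain the expansion with $|z_1|\le n^{o(1)}R_0^{-\gamma}$ and error $n^{o(1)}\ell^{-\gamma}(\ell/R_0)^{\min(1,2\gamma)}$. This is enough, because $\min(1,2\gamma)>\gamma$.

For general $y$, translate $\xi$ by $-y$ and replace the points outside $B(0,cn/2)$ by quantiles. The new configuration is good, and its height in that box is $h(\cdot+y)+y$ modulo $1$. The conditional law changes by $O_\prec(R_0/n)$ in total variation, and $T$ changes by $y+O_\prec(R_0/n)$ modulo $1$. This gives the expansion for $y$.

It remains to show that $\osc\Pi^0_{R_0}W_0\ge R_0^{-\gamma}n^{-o(1)}$. Fix a small $\delta>0$ and let $N=\lfloor R_0n^\delta\rfloor$. Consider the circular $\beta$-ensemble of $N$ points $u_j=e^{2\pi ix_j/N}$, $|x_j|\le N/2$, and complete it by the quantiles of $\nu$ outside this interval. The resulting law $P^\circ$ is rigid, since the angles are all within $2\pi s/N$ of their equally spaced positions with probability at least $1-3Ne^{-cs^2/\log N}$ \cite[Section 1.3]{La}.

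Let $\mathbf e=\prod_ju_j^{-1}$, so that $E^\circ\mathbf e=0$. The Morris integral \cite[Chapter 4]{Fo} is
\[
\int_{\mathbb T^m}\prod_ju_j^{(a'-b')/2}|1+u_j|^{a'+b'}\prod_{i<j}|u_i-u_j|^{2\lambda}
=\prod_{j=0}^{m-1}\frac{\Gamma(\lambda j+a'+b'+1)\,\Gamma(\lambda j+\lambda+1)}{\Gamma(\lambda j+a'+1)\,\Gamma(\lambda j+b'+1)\,\Gamma(\lambda+1)},
\]
with respect to normalized Haar measure. Take $\lambda=\beta/2$, $m=N-1$, and divide the case $(a',b')=(\lambda-1,\lambda+1)$ by the case $(\lambda,\lambda)$. This shows that the expectation of $\mathbf e$, given a point at $x$, is $\pm e^{-2\pi ix}\prod_{j=1}^{N-1}j/(j+\gamma)$. The Fourier transform of $w$ does not vanish at $2\pi$, so
\begin{equation}\label{Mor}
|E^\circ\{W_0\mathbf e\}|\ge cN^{-\gamma}.
\end{equation}

Given the points outside $B(0,R_0)$, let $D$ be the density of $P^\circ$ with respect to $\Pi^0_{R_0}$. Put $g(x)=(\pi/N)\cot(\pi x/N)-1/x$. Since the cotangent has zero principal value over a period,
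\[
\partial_i\log D=\beta\int_{|z|\le N/2}g(x_i-z)\,dh(z)-\beta\int_{|z|>N/2}\frac{dh(z)}{x_i-z}\prec\frac1N .
\]
Apply (\ref{cov}) to $W_0$ and $H=D\mathbf e$ under $\Pi^0_{R_0}$, and average over the exterior. The function $\Pi^0_{R_0}H$ has modulus at most $1$ and mean zero under $P^\circ$. Hence, by Lemma \ref{l:mix},
\[
|E^\circ\{W_0\mathbf e\}|\le\osc\Pi^0_{R_0}W_0+n^{o(1)}R_0^{1-\gamma}/N .
\]
The last term is $o(N^{-\gamma})$. As $\delta$ is arbitrary, (\ref{Mor}) gives the required bound. \hfill$\square$

\pf{Lemma \ref{l:G}} \emph{The choice of $Y$.} Fix $\lambda<1/2$ such that $d=\log2/\log(1/\lambda)\ge1-\eta$. Put
\[
L_j=4r(1-2\lambda)^{-1}\lambda^{-j},\qquad s_j=(1-2\lambda)L_j .
\]
For each even $k$ with $n^{1-2\eta}\le L_k\le n^{1-\eta}/2$, perform $k$ steps of the Cantor construction of ratio $\lambda$ on $[L_k,2L_k]$. We call the result the $k$th tree, and we say that its intervals of length $L_j$ have level $j$. The number of trees is of order $\log n$. Let $Y$ consist of all the solutions from Step 2 that lie in the intervals of level $0$.

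On the $k$th tree we take $g_y=g$ constant and put $\Gamma_j=gr(2\lambda^\gamma)^j$. We fix $g$ by requiring $\Gamma_k=g_0$, a small constant chosen below. This is allowed, since
\[
\varepsilon_y=gr^\gamma/B_n\le n^{o(1)}L_k^{\gamma-1}(L_k/r)^{1-d}\le\varepsilon .
\]

\emph{Monotonicity.} Let $\mathsf C$ be the covariance of $(\varphi_y)$. Fourier expansion gives
\begin{equation}\label{CG}
Z(\psi)=\sum_{e\in\mathbb Z^Y}c_e\,e^{-(e,\mathsf Ce)/2}\cos(e,\psi),\qquad c_e>0 .
\end{equation}
So $\cD$ is the mean of $(e,\psi^*)^2$ for these weights, and $\cD\ge2(1-Z(\psi^*)/Z(0))$.

If $\varphi'$ is an independent copy of $\varphi$, then $\varphi+\varphi'$ and $\varphi-\varphi'$ are independent and identically distributed. Writing each sum of two cosines as a product and expanding the exponential, we get $Z(\psi')Z(\psi'')=\mathsf B(\psi'+\psi'',\psi'-\psi'')$, with a positive semidefinite kernel $\mathsf B$. Therefore
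\[
2Z(\psi)Z(\zeta)\le Z(0)\big(Z(\psi+\zeta)+Z(\psi-\zeta)\big).
\]
Averaging over a centred Gaussian $\zeta$ shows that $Z(\psi)/Z(0)$ increases with $\mathsf C$, and hence that $\cD$ decreases with $\mathsf C$. In particular we may add to each tree an independent Gaussian constant and let its variance tend to infinity. This restricts (\ref{CG}) to vectors $e$ with sum zero on each tree.

\emph{Decoupling the trees.} Let $\phi$ be smooth and even, supported in $[-\frac12,\frac12]$, constant on $[-\frac12+\epsilon',\frac12-\epsilon']$, with $\int\phi^2=1$. With a white noise $W$, put
\[
\zeta_{s,s'}(x)=\sqrt{2\gamma}\iint_{s<t<s'}\phi\Big(\frac{x-z}t\Big)\frac{W(dz,dt)}t .
\]
The field $\zeta_{0,s}$ has range $s$. Its covariance is $2\gamma\log(s/|x-x'|)$ plus a smooth function of $(x-x')/s$.

The covariance $\mathsf C$ is the mollification by $p_r$ of the kernel $4\pi G_I/\beta$, which has the same logarithmic singularity. Let $\mathsf C^\sharp$ correspond to independent copies of $\zeta_{0,s_{k-1}}$, one on each tree $k$. On the product of the convex hulls of two trees $k\le k'$, the kernel of $\mathsf C-\mathsf C^\sharp$ is smooth, and its derivatives of order $j\ge1$ are $O(L_{k'}^{-j})$.

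Let $\|e_k\|$ be the $H^{-3}$ norm of the measure $\sum e_yp_r(x-y)\,dx$ on tree $k$, after dilation by $1/L_k$. If $e_k$ and $e_{k'}$ both have sum zero, then
\[
|(e_k,(\mathsf C-\mathsf C^\sharp)e_{k'})|\le C(L_k/L_{k'})\|e_k\|\,\|e_{k'}\| .
\]
By Schur's test, $(e,\mathsf Ce)\le(e,\mathsf C^\sharp e)+C\sum_k\|e_k\|^2$. Hence $\cD\ge\sum_k\cD_k$, where $\cD_k$ is computed on the $k$th tree alone for the field
\[
\zeta_{0,s_{k-1}}+\chi_k+\theta .
\]
The three terms are independent, $\theta$ is a uniform constant in $[0,2\pi]$, and $\chi_k$ is a stationary Gaussian field with covariance form $C\|e_k\|^2$. The field $\chi_k$ is $C^1$ on the scale $L_k$. It remains to prove that $\cD_k\ge c$.

\emph{Integration along a tree.} Enlarge each interval $I$ of level $j$ by $r$ on both sides. The enlarged intervals are at distance at least $s_j$ from each other. For a function $f$ on one of them put $\|f\|_j=\sup|f|+L_j\sup|f'|$ and $f_r=p_r*f$. Define
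\[
U_I(f)=\log E\exp\sum_{y\in Y\cap I}g\cos(f+\zeta_{0,s_j})_r(y),\qquad
U^1_I(f)=ge^{-v_j/2}\sum_{y\in Y\cap I}\cos f_r(y),
\]
where $v_j=\Var(\zeta_{0,s_j})_r=2\gamma\log(L_j/r)+O(1)$. Note that $ge^{-v_j/2}|Y\cap I|\asymp\Gamma_j$. Let $[\,\cdot\,]_j$ denote the Lipschitz constant with respect to $\|\cdot\|_j$. We claim that, for small $g_0$,
\begin{equation}\label{RG}
[U_I-U_I^1]_j\le C\Gamma_j^2 .
\end{equation}

Let $S$ be the sum of $U_{I'}$ over the two children of $I$, and let $\zeta=\zeta_{s_{j-1},s_j}$. By independence,
\[
U_I(f)=\log Ee^{S(f+\zeta)}=ES(f+\zeta)+\cR_I(f).
\]
The derivative of $\cR_I$ is the covariance of the derivative of $S$ with $e^S/Ee^S$. We have $|S(f+\zeta)-S(f)|\le[S]_j\|\zeta\|_j$, and $\|\zeta\|_j$ has uniform Gaussian tails. So $[\cR_I]_j\le C[S]_j^2\le C\Gamma_j^2$, provided that (\ref{RG}) holds on the lower levels. The same is true for $j=0$, with $S$ the sum of the cosines. Iterating, we get
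\[
U_I(f)-U_I^1(f)=\sum_{i\le j}\ \sum_{I'\subset I\text{ of level }i}E\cR_{I'}(f+\zeta_{s_i,s_j}).
\]

To bound the derivative of a summand in a direction $f'$ with $\|f'\|_j\le1$, split $f'$ on $I'$ into a constant and a part of norm $\|\cdot\|_i\le C\lambda^{j-i}$. The derivative of $\cR_{I'}$ along constants is $2\pi$-periodic under constant shifts, with mean zero. Because $\phi$ has a plateau, the restriction of $\zeta_{s_i,s_j}$ to the enlarged $I'$ contains an independent Gaussian constant of variance at least $2\gamma'\log(L_j/L_i)-C$, where $\gamma'=\gamma(1-C\epsilon')$. Each summand therefore has Lipschitz constant at most $C\lambda^{\gamma'(j-i)}\Gamma_i^2$. Since $2\lambda^\gamma>1$, we can choose $\epsilon'$ so that $2\lambda^{\gamma'}<(2\lambda^\gamma)^2$. Then
\[
\sum_{i\le j}(2\lambda^{\gamma'})^{j-i}\Gamma_i^2\le C\Gamma_j^2 .
\]
The induction uses only the consequence $[U_{I'}]_i\le2\max[U^1_{I'}]_i$ of (\ref{RG}), which holds for small $g_0$. So the constants do not grow, and (\ref{RG}) follows.

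\emph{The top of the tree.} Let $I_1,I_2$ be the two intervals of level $j=k-1$. Expand
\[
e^{U_{I_l}(f+\theta)-U_{I_l}(0)}=\sum_{q\in\mathbb Z}Z_l^q(f)e^{iq\theta},\qquad l=1,2 .
\]
The left side is at most $1$, by the expansion (\ref{CG}). With (\ref{RG}) this gives
\[
Z_l^{\pm1}(f)=\tfrac12ge^{-v_j/2}\sum_{y\in Y\cap I_l}e^{\pm if_r(y)}+O\big(g_0^2(1+\|f\|_j)^2\big).
\]
Up to a constant factor, the partition function of the tree is
\[
Z_k(f)=\sum_qz_q(f),\qquad z_q(f)=E\{Z_1^q(f+\chi_k)Z_2^{-q}(f+\chi_k)\},\qquad Z_k(0)\le1 .
\]
Each $z_q$ is a positive combination of exponentials $e^{i(e,f_r)}$, so $\Re z_q(f)\le z_q(0)$. Each is also invariant under adding constants to $f$.

The vector $\psi^*$ has the form $f_r$. On the tree, $f(x)=2(\beta\pi)^{-1}\log x+\mathrm{const}+o(1)$ in the norm $\|\cdot\|_j$. Thus $c\le\psi^*_{y'}-\psi^*_y\le\pi$ for $y\in I_1$, $y'\in I_2$. Keeping only $q=1$, we obtain
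\begin{align*}
Z_k(0)-Z_k(f)&\ge\frac{g^2e^{-v_j}}4\sum_{y,y'}e^{-\frac12\Var((\chi_k)_r(y)-(\chi_k)_r(y'))}\big(1-\cos(\psi^*_y-\psi^*_{y'})\big)-Cg_0^3\\
&\ge cg_0^2-Cg_0^3 .
\end{align*}
For small $g_0$ this gives $\cD_k\ge cg_0^2$. Summing over the trees proves the lemma. \hfill$\square$

\end{document}
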